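\documentclass[oneside,a4paper,11pt,reqno]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\jp}[1]{\langle #1\rangle}
\allowdisplaybreaks

\title[Energy expansion for three-body interactions]{Third order expansion of the ground state energy of the dilute Bose gas with three-body interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study bosons in three dimensions with a bounded, repulsive three-body interaction of finite range. In the thermodynamic limit at small density $\rho$, we determine the ground state energy per volume up to $o(\rho^5)$. The term of order $\rho^4$, conjectured by Nam, Ricaud and Triay, comes from four-body scattering and is always negative. The term of order $\rho^5$ is the sum of a five-body scattering energy and a universal correction of Lee--Huang--Yang type.
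\end{abstract}

\maketitle

\section{Introduction}

Two effects determine the ground state energy of a dilute Bose gas: collisions of a few particles, and the zero-point motion of sound waves. For a pair interaction with scattering length $a$, both appear in the Lee--Huang--Yang formula~\cite{LHY} for the energy per volume,
\begin{equation}\label{eq:LHY}
e_{\rm 2B}(\rho)=4\pi a\rho^2\Big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}+o\big(\sqrt{\rho a^3}\big)\Big).
\end{equation}
The first term was established by Dyson~\cite{Dys} and Lieb--Yngvason~\cite{LY}. For the second one, the upper bound is due to Yau--Yin~\cite{YY} (see~\cite{BCS,BBCOS} for more general potentials) and the lower bound to Fournais--Solovej~\cite{FS1,FS2}.

Less is known when the particles interact only in triples. For a bounded, compactly supported potential $V\ge0$, Nam, Ricaud and Triay~\cite{NRT} proved that
\begin{equation}\label{eq:NRT}
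e_{\rm 3B}(\rho)=\tfrac16\, b_{\mathcal M}(V)\rho^3\,(1+O(\rho^\nu))
\end{equation}
for some $\nu>0$, where $b_{\mathcal M}(V)$ is the three-body scattering energy. Visconti~\cite{Vis} extended the leading order to integrable potentials and to combined two- and three-body forces. Junge--Visconti~\cite{JV} obtained the upper bound for hard cores, with $\nu=4/7$. In~\cite[Conjecture~8]{NRT2} it was predicted that the relative error in~\eqref{eq:NRT} is $C(V)\rho+o(\rho)$.

The closest result to ours is that of Brooks~\cite{Bro}. For smooth $V$, he derived the second order in the Gross--Pitaevskii regime, where the size of the system is of order $1/\rho$. He showed that its coefficient is negative for weak potentials, and he anticipated a Lee--Huang--Yang term at third order. To our knowledge, no term after the first has been obtained in the thermodynamic limit. Here we obtain both the second and the third term in this limit, under the assumptions of~\cite{NRT}.

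\section{Main result}

\subsection{Model}
Let $0\le V\in L^\infty(\R^6)$ be compactly supported and non-zero, and assume that $V(x_1-x_2,x_1-x_3)$ is symmetric in $x_1,x_2,x_3$. The letter $T$ always stands for a set of three indices, and $V_T$ for the interaction of the corresponding particles. We consider
\[
H_N=-\sum_{i=1}^N\Delta_{x_i}+\sum_{T\subset[N]}V_T,\qquad [N]=\{1,\dots,N\}.
\]
Let $E_N$ be its bosonic ground state energy on the torus of side $L$, and let
\[
e_{\rm 3B}(\rho)=\lim_{L\to\infty,\ N/L^3\to\rho}E_N/L^3 .
\]
This limit exists and is convex in $\rho$~\cite{Rue}. At the small densities considered here, Dirichlet and Neumann conditions give the same value.\footnote{For the Neumann conditions of~\cite{NRT}, localize each particle into the bulk or into a boundary layer of width $\sqrt L$. This costs $O(N/L)$. By~\eqref{eq:Neu} below, $n$ particles in the layer have energy at least $cn-o(L^3)$, and $c$ exceeds the slope of $e_{\rm 3B}$ at small density.}

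\subsection{Scattering energies}
A \emph{$k$-body kernel} is a translation invariant function $w$ of $X=(x_1,\dots,x_k)\in(\R^3)^k$. Its integral $\int w$ and its norms $\|w\|_q$ are taken with $x_1$ fixed. We write $|X|^2=\sum_i|x_i-\bar x|^2$, where $\bar x$ is the center of mass, and $\jp X=1+|X|$. For $S\subset[k]$ we let $X_S=(x_i)_{i\in S}$. The symbols $\nabla$ and $\Delta$ refer to all variables. On kernels, $\Delta$ is the Euclidean Laplacian in dimension $3k-3$.

On the whole space, let $f_k=\lim_{\tau\to\infty}e^{-\tau H_k}1$ be the zero-energy solution, and let $\omega=1-f_3$. The Feynman--Kac formula and Jensen's inequality give $0<c_k\le f_k\le1$ and
\begin{equation}\label{eq:fk}
1-f_k=(-\Delta)^{-1}\sum_TV_Tf_k,\qquad 0\le f_3(X_T)-f_k(X)\le\sum_{T'\ne T}\omega(X_{T'}).
\end{equation}
The scattering energy in~\eqref{eq:NRT} is $b:=b_{\mathcal M}(V)=\int Vf_3$. Define
\[
v_3=-\log f_3,\qquad v_4=-\log f_4-\sum_{T\subset[4]}v_3(X_T),\qquad f_k^<=\exp\Big(-\sum_{S\subsetneq[k]}v_S\Big),
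\]
where $v_S=v_{|S|}(X_S)$ and $v_S=0$ for $|S|\le2$. The same convention applies to other families of kernels below. For $k=4,5$, the \emph{$k$-body scattering energy} is
\begin{equation}\label{eq:bk}
b_k=-\sum_{\substack{S,S'\subsetneq[k]\\ S\cup S'=[k]}}\int\nabla v_S\cdot\nabla v_{S'}\Big(f_k^<f_k-\1_{\{|S\cap S'|=1\}}e^{-2v_S-2v_{S'}}\Big).
\end{equation}
The sum is over ordered pairs, and the subtracted term occurs only for $k=5$. We will see that these integrals converge absolutely.

\subsection{Main result}

\begin{theorem}\label{thm}
Let $V$ be as above. As $\rho\to0$,
\begin{equation}\label{eq:main}
e_{\rm 3B}(\rho)=\frac b6\,\rho^3+\frac{b_4}{24}\,\rho^4+\Big(\frac{b_5}{120}+\frac{2\sqrt2}{15\pi^2}\,b^{5/2}\Big)\rho^5+o(\rho^5).
\end{equation}
Moreover,
\begin{equation}\label{eq:b4}
b_4=-12\int V_{\{1,2,3\}}\,\omega(x_1,x_2,x_4)\,f_4<0 .
\end{equation}
\end{theorem}

\begin{remark}
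The first two terms prove the conjecture of~\cite{NRT2} mentioned above. The term containing $b^{5/2}$ equals the second term of~\eqref{eq:LHY} for the effective scattering length $a=b\rho/(8\pi)$. The potential is fixed throughout. We do not obtain a rate for the remainder, and we do not treat hard cores.
\end{remark}

The proof uses the positivity of the ground state to regard it as a point process. Section~\ref{sec:corr} compares such a process with the Poisson process. In Section~\ref{sec:short} we extract the scattering energies by a ground state substitution, with a function of Jastrow--Feenberg type~\cite{Jas,Fee}. Jastrow factors were used for upper bounds in the thermodynamic limit in~\cite{BCGOPS,JV}. In Section~\ref{sec:long} we complete a second square, modelled on the phonon factor of Reatto--Chester~\cite{RC}. The resulting identity gives the lower bound in Section~\ref{sec:LB} and the upper bound in Section~\ref{sec:UB}.

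\section{Correlation estimates}\label{sec:corr}

Let $\xi=1/\rho$. We write $A\lesssim B$ if $A\le CB$, and $A\prec B$ if $A\le C_\sigma\rho^{-\sigma}B$ for every $\sigma>0$. The constants do not depend on $\rho$ or $L$, and $\rho$ is always small. The limit $L\to\infty$ is taken first, and terms which vanish in this limit are omitted. Thus we identify kernels with their periodizations, and normalized momentum sums with $\int_p:=(2\pi)^{-3}\int dp$. We set $P_\tau=e^{\tau\Delta}$ and denote its kernel in three dimensions by $\phi_\tau$.

A \emph{state} is a non-negative, normalized, translation invariant vector $\Psi$ in the bosonic Fock space over the torus, with mean density $\rho$. Its energy per volume is $\cE(\Psi)$. We view $\Psi^2$ as the law of a random configuration $Y$, with expectation $\E$ and correlation functions $\rho^{(k)}(X)=\|a_{x_1}\cdots a_{x_k}\Psi\|^2$. We write $\|F\|_{(q)}=(\E|F|^q)^{1/q}$. All random fields below are stationary, and inside an expectation they are evaluated at the origin. Given a particle at $x$, the expectation over the other particles is $\E_xF=\rho^{-1}\langle a_x\Psi,Fa_x\Psi\rangle$.

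A family of states is \emph{admissible} if $\rho^{(k)}\le C_k\rho^k$ for all $k$. The correlation functions of $\E_x$ then obey bounds of the same form. For $\tau\ge\rho^{-2/3}$, all moments of the density fluctuation
\[
m_\tau(x)=\rho^{-1}\sum_{y\in Y}\phi_\tau(x-y)-1
\]
are then bounded.

For a $k$-body kernel $w$ and $J\subset[k]$, let $w^{[J]}=\int|w|\,dX_{[k]\setminus J}$ be the marginal of $|w|$. Put
\[
\Av(w)=\rho^{-k}\int w\rho^{(k)},\qquad \Sigma_w(x)=\rho^{1-k}\sum_{\substack{y_2,\dots,y_k\in Y\\ \text{distinct}}}w(x,y_2,\dots,y_k),
\]
\[
\|w\|_*=\sum_{|J|\ge2}\rho^{(1-|J|)/2}\|w^{[J]}\|_2 .
\]
Let $\|w\|_\circ$ be the part of the last sum with $1\in J$. In an admissible state, the terms of $\E\Sigma_w^2$ in which the two tuples share a point are $O(\|w\|_\circ^2)$. Hence
\begin{equation}\label{eq:crude}
|\Av(w)|\lesssim\|w\|_1,\qquad \|\Sigma_w\|_{(2)}\lesssim\|w\|_1+\|w\|_\circ .
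\end{equation}

The norms $\|\cdot\|_1$ and $\|\cdot\|_*$ do not increase when a variable is integrated out or convolved with $\phi_\tau$. Let $w\otimes w'$ be the product of two kernels which share only their first variable. Minkowski's inequality gives
\begin{equation}\label{eq:prod}
\|w\otimes w'\|_*\lesssim\|w\|_1\|w'\|_*+\|w\|_*\|w'\|_1+\|w\|_*\|w'\|_* .
\end{equation}
Likewise, if $z(y,X)=h(y-x_*)w(X)$, where $x_*$ is a fixed convex combination of the $x_i$, then
\begin{equation}\label{eq:prod2}
\|z\|_\circ\lesssim\rho^{-1/2}\|h\|_2(\|w\|_1+\|w\|_*),\qquad \|z\|_*\le\|z\|_\circ+\|h\|_1\|w\|_* .
\end{equation}

For $\rho^{-1/3}\le\ell\le\xi$, we measure density fluctuations and the lack of condensation at scale $\ell$ by
\[
\cX_\ell=\frac1{\rho\ell^3}+\E m_{\ell^2}^2+\frac1\rho\int\phi_{\ell^2}(x)\|a_x\Psi-a_0\Psi\|^2dx .
\]
The symbol $\E^\#$ stands for any of $\E$, $\E_0$ and $\int\phi_{\ell^2}(y)\E_y\,dy$.

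\begin{lemma}[Comparison with the Poisson process]\label{lem:P}
For admissible states and all $k$-body kernels $w$,
\begin{align}
\Big|\Av(w)-\int w\Big|&\prec\cX_\ell\|w\|_1+\cX_\ell^{1/2}\|w\|_*,\label{eq:P1}\\
\E^\#\Big(\Sigma_w-\int w\Big)^2&\prec\cX_\ell\|w\|_1^2+\|w\|_*^2 .\label{eq:P2}
\end{align}
\end{lemma}

\begin{proof}
Write $\cX=\cX_\ell$ and $\phi=\phi_{\ell^2}$, and note that $\rho^2\le\cX\lesssim1$. For $0\le\alpha\le1$, let $({\rm A}_\alpha)$ and $({\rm B}_\alpha)$ denote~\eqref{eq:P1} and~\eqref{eq:P2}, for all $k$, with $\cX^\alpha$ in place of $\cX$. By~\eqref{eq:crude}, $({\rm A}_0)$ holds. It suffices to prove $({\rm A}_\alpha)\Rightarrow({\rm B}_\alpha)\Rightarrow({\rm A}_{(1+\alpha)/2})$, since iteration brings $\alpha$ arbitrarily close to $1$.

\emph{Step 1.} Expand the square in~\eqref{eq:P2}. Tuples with a common point contribute $O(\|w\|_*^2)$. For $\E_0$ the other terms are
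\[
\Av(w\otimes w)-2\Av(w)\int w+\Big(\int w\Big)^2.
\]
For $\E$ we get the same expression, with the first variable of $w\otimes w$ and of $w$ integrated out. For the third expectation these kernels are multiplied by $\phi(x_1-y)$, with a new variable $y$, before $x_1$ is integrated out. In each case the main terms in $({\rm A}_\alpha)$ cancel. By~\eqref{eq:prod} and $\|\phi\|_*\lesssim\cX^{1/2}$, the errors are $\prec\cX^\alpha\|w\|_1^2+\|w\|_*^2$.

\emph{Step 2.} Let $w'$ be the convolution of $w$ with $\phi$ in the first variable, and let $\psi_x=a_x\Psi$. By symmetrization and translation invariance,
\[
\Av(w)-\Av(w')=\frac1{2\rho}\int\phi(x)\big\langle\psi_x-\psi_0,\,(\Sigma_w(x)-\Sigma_w(0))(\psi_x+\psi_0)\big\rangle dx .
\]
By the Cauchy--Schwarz inequality and $({\rm B}_\alpha)$, this is $\prec\cX^{1/2}(\cX^{\alpha/2}\|w\|_1+\|w\|_*)$ in absolute value. We repeat this in each variable. After restoring the terms with coinciding particles, we arrive at
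\[
\int w(X)\,\E\prod_{j=1}^k\big(1+m_{\ell^2}(x_j)\big)+O\big(\|w\|_1/(\rho\ell^3)\big).
\]
Here $\E m_{\ell^2}=0$, and $\E|m_{\ell^2}|^j\prec\cX$ for $j\ge2$ by interpolation with high moments. This proves $({\rm A}_{(1+\alpha)/2})$.
\end{proof}

We call an admissible family \emph{regular} if $\inf_\ell\cX_\ell\prec\rho^2$. Then~\eqref{eq:P1}, and~\eqref{eq:P2} for $\E$, hold with $\rho^2$ in place of $\cX_\ell$.

\section{Few-body correlations}\label{sec:short}

Fix $0<\delta\le1/100$ and set
\begin{gather*}
r=\rho^{\delta-1},\quad t=r^2,\quad \hbar=(\rho r^3)^{-1}=\rho^{2-3\delta},\quad s_4=\rho^{-2/5},\quad s_5=\rho^{-3/10},\\
m=m_t,\quad g=\frac{b\rho^2}2,\quad \gamma(p)=e^{-2tp^2},\quad \Gamma=g^2\int_p\frac{2\gamma-\gamma^2}{p^2},\\
e_0=\frac b6\rho^3+\frac{b_4}{24}\rho^4+\frac{b_5}{120}\rho^5,\qquad D_j(X)=\sum_T\jp{X_T}^{-j}.
\end{gather*}
We will construct symmetric kernels $u_3,u_4,u_5$ and let $U=\sum_Su_S$, where $S$ runs over all sets of three, four or five particles. Put $u_k=0$ for $k\ge6$ and
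\[
W_k=\1_{\{k=3\}}V+\Delta u_k-\sum_{S\cup S'=[k]}\nabla u_S\cdot\nabla u_{S'},\qquad 3\le k\le9 .
\]
Integration by parts gives
\begin{equation}\label{eq:gsr}
\cE(\Psi)=\cD+\sum_{k=3}^9\frac{\rho^k}{k!}\Av(W_k),\qquad \cD:=L^{-3}\|\nabla\Psi+\Psi\nabla U\|^2 .
\end{equation}
We will often use that, by translation invariance,
\begin{equation}\label{eq:mom}
\sum_{i\in S}\nabla_iu_S=0 .
\end{equation}

\subsection{Three particles}
The heat kernel on three-body kernels is
\[
h_\tau(X)=\int\prod_{i=1}^3\phi_\tau(x_i-y)\,dy=c\,\tau^{-3}e^{-|X|^2/4\tau},
\]
and $G=\int_0^\infty h_\tau\,d\tau=c'|X|^{-4}$ is the Green function. By~\eqref{eq:fk}, $\nabla v_3$ and $\Delta v_3$ are bounded, and $\nabla^j(v_3-bG)=O(|X|^{-5-j})$ at infinity.

Let $\chi=(1+|X|^2/4t)e^{-|X|^2/4t}$, so that $\chi G=\int_0^th_\tau\,d\tau$. Fix a smooth function $0\le\chi_0\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We define
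\[
u_3=\chi\,\chi_0(|X|/\xi)\,v_3,\qquad d=v_3-u_3 .
\]
The factor $\chi_0$ only produces errors $O(\rho^\infty)$. With $\mathsf a=\jp X^{-4}e^{-|X|/r}$ we have
\begin{equation}\label{eq:u3}
|\nabla^ju_3|\lesssim\jp X^{-j}\mathsf a,\qquad|\nabla^jd|\lesssim\jp X^{-j}(r+|X|)^{-4}
\end{equation}
for $j=0,1$, and also for $j=2$ outside a fixed ball. By elliptic regularity, $\|\nabla^2u_3\|_1\prec1$. The superscripts ``near'' and ``far'' will denote restriction to $|X|\le s_4$ and to $|X|>s_4$. Direct integration gives
\begin{equation}\label{eq:a}
\|\mathsf a\|_1\lesssim r^2,\quad\|\mathsf a\|_*\lesssim\rho^{-1},\quad\|\mathsf a^{\rm near}\|_1\lesssim s_4^2,\quad\|\mathsf a^{\rm far}\|_*\lesssim\rho^{-1+\delta/2}.
\end{equation}

The scattering equation gives $W_3=-\Delta d+2\nabla v_3\cdot\nabla d-|\nabla d|^2$. Since $-\Delta((1-\chi)G)=h_t$, the kernel $w_3=W_3-bh_t$ satisfies $|w_3|\lesssim\jp X^{-3}(r+|X|)^{-4}$. The divergence theorem gives $\int(-\Delta d)=b$. Therefore
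\begin{equation}\label{eq:w3}
\|W_3\|_\infty\lesssim r^{-4},\quad\|w_3\|_1\lesssim r^{-1},\quad\|w_3\|_*\prec\rho^{-1/2}r^{-5/2},\quad\Big|\int w_3\Big|\prec r^{-4}.
\end{equation}

Write $\bar w(x_1-x_2)=\int w\,dx_3$, so that $\bar h_\tau=\phi_{2\tau}$. The asymptotics of $v_3$ imply
\begin{equation}\label{eq:bar}
\Big|\nabla\bar u_3-b\int_0^t\nabla\phi_{2\tau}\,d\tau\Big|\lesssim\frac1{|x|^2(1+|x|)},\qquad
\Big|\nabla\bar d-b\int_t^\infty\nabla\phi_{2\tau}\,d\tau\Big|\lesssim\frac1{(r+|x|)^3}.
\end{equation}
The Fourier transforms of $\int_0^t\phi_{2\tau}d\tau$ and $\int_t^\infty\phi_{2\tau}d\tau$ are $(1-\gamma)/2p^2$ and $\gamma/2p^2$. Their gradients are $O(|x|^{-2})$ and $O((r+|x|)^{-2})$. Hence
\begin{equation}\label{eq:Gamma}
\int\big(|\nabla\bar v_3|^2-|\nabla\bar u_3|^2\big)=\int\big(2\nabla\bar u_3\cdot\nabla\bar d+|\nabla\bar d|^2\big)=\rho^{-4}\Gamma+O(r^{-2}\log r).
\end{equation}

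\subsection{Four and five particles}

\begin{lemma}\label{lem:u45}
There are symmetric kernels $u_4,u_5$, supported in $|X|\le C\xi$ and with bounded Laplacians, which have the following properties for $k=4,5$.
\begin{itemize}
\item[(a)] $|u_k|\lesssim D_2\jp X^{-5}$ and $|\nabla u_k|\lesssim D_3\jp X^{-5}$. Moreover $u_5=O(\rho^\infty)$ where $\min_T|X_T|\ge\rho^{-1/3}$.
\item[(b)] $\|u_4\|_1+\|\jp X\nabla u_4\|_1\prec\rho^{-4/5}$, $\|u_5\|_1\prec\rho^{-6/5}$ and $\|\nabla u_5\|_1\prec\rho^{-9/10}$.
\item[(c)] There is a kernel $w_k$ with $\|W_k-w_k\|_1\lesssim\rho^{3/2}$ and
\begin{equation}\label{eq:wk}
\rho^k\|w_k\|_1\prec\rho^{3+2\delta},\qquad\rho^k\|w_k\|_*\prec\rho^{4+\delta/2}.
\end{equation}
\item[(d)] $\int w_4=b_4+24\rho^{-4}\Gamma+o(\rho)$ and $\int w_5=b_5+o(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Steps 1--4 are carried out first for $k=4$ and then for $k=5$. Let
\[
F^<=\exp\Big(-\sum_{S\subsetneq[k]}u_S\Big),\quad W^<=\sum_{S\subsetneq[k]}W_S,\quad q_k=\sum_{\substack{S,S'\subsetneq[k]\\S\cup S'=[k]}}\nabla u_S\cdot\nabla u_{S'} .
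\]
Then $H_kF^<=(W^<-q_k)F^<$. We have $\|W^<\|_\infty\lesssim\rho^3$ by~\eqref{eq:w3} and, when $k=5$, by Step 4 for $k=4$.

\emph{Step 1: The sources.} In each term of $q_k$ the sets $S$ and $S'$ intersect, so $|X_S|+|X_{S'}|\gtrsim|X|$. Thus $|q_k|\lesssim D_5\jp X^{-5}$. In particular $\|q_4\|_1\lesssim1$ and $\|\jp Xq_4\|_1\prec1$.

Split $q_5=q^{\rm tree}+q^{\rm loop}$, where $q^{\rm tree}$ contains the pairs of triples with one common index. We claim that
\begin{equation}\label{eq:tree}
|q^{\rm tree}|\lesssim D_4\jp X^{-6}e^{-c|X|/r}.
\end{equation}
This follows from~\eqref{eq:u3} if $|X|$ is bounded, and for the terms in which both triples have size at least $c_0|X|$. If $|X_T|<c_0|X|$ with $c_0$ small, we add the three terms in which $T$ is paired with $\{i\}\cup T^c$, $i\in T$. The vector $\nabla_1u_3(x_i,X_{T^c})$ varies with $i$ by $O(|X_T||X|^{-6}e^{-c|X|/r})$. So~\eqref{eq:mom} gives~\eqref{eq:tree}.

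The two-point marginals of the majorants $\jp X^{-5}$ of $|\nabla u_3|$ and $D_3\jp X^{-5}$ of $|\nabla u_4|$ are $O(\jp{X_J}^{-2})$. The three-point marginals of the second majorant are $O(\jp{X_J}^{-4})$. All of these are square integrable. Multiplying the majorants therefore gives an integrable bound on $q^{\rm loop}$ which does not depend on $\rho$.

We put $q_4'=q_4$ and $q_5'=q_5\1(\min_T|X_T|\le s_5)$, and $q_k''=q_k-q_k'$. Then $\|q_5'\|_1\prec s_5^2$ and $\|q_5''\|_\infty\lesssim s_5^{-10}$.

\emph{Step 2: Definition.} Let
\[
\psi=\int_0^{s_k^2}e^{-\tau H_k}(q_k'F^<)\,d\tau,\qquad F_k=F^<+\psi,\qquad u_k=-\log(F_k/F^<).
\]
The kernel of $e^{-\tau H_k}$ lies between $0$ and that of $P_\tau$. By Duhamel's formula,
\begin{equation}\label{eq:pos}
\|F_k-e^{-s_k^2H_k}F^<\|_\infty\lesssim s_k^2\big(\|q_k''\|_\infty+\|W^<\|_\infty\big)=o(1).
\end{equation}
Since $F^<\ge cf_k$ and $e^{-\tau H_k}f_k=f_k$, it follows that $c\le F_k\le C$.

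By Gaussian decay, $\psi$ and $\nabla\psi$ are $O(\rho^\infty)$ at distance at least $\frac12\rho^{-1/3}$ from the support of $q_5'$ when $k=5$. For both values of $k$ this also holds for $|X|\ge C\xi$. We multiply $\psi$ by $\chi_0(|X|/C\xi)$ without changing notation, and omit the resulting errors $O(\rho^\infty)$.

\emph{Step 3: Proof of (a) and (b).} We have $|\psi|\lesssim\hat\psi:=\int_0^{s_k^2}P_\tau|q_k'|\,d\tau$. Duhamel's formula relative to $P_\tau$, together with $\sum_TV_T+|\nabla F^<|\lesssim D_5$, gives
\begin{equation}\label{eq:grad}
|\nabla u_k|\lesssim D_5\hat\psi+\int_0^{s_k^2}\tau^{-1/2}P_{2\tau}\big(|q_k'|+D_5\hat\psi\big)\,d\tau .
\end{equation}
In dimension $n=3k-3$, and for $j=1,2$,
\begin{equation}\label{eq:conv}
|\cdot|^{j-n}*\big(D_5\jp\cdot^{-5}\big)\lesssim D_{4-j}\jp X^{-5}.
\end{equation}
Indeed, in the region $|X'|\ge|X|/2$ we extract $\jp X^{-5}$ and integrate out all variables except $X_T'$. This leaves the convolution $|\cdot|^{j-6}*\jp\cdot^{-5}\lesssim\jp\cdot^{j-5}$ in $\R^6$. In the region $|X'|<|X|/2$ the source has mass $O(1)$ if $k=4$ and $O(|X|^2)$ if $k=5$, so the contribution is $O(\jp X^{j-9})$.

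The pointwise bounds in (a) follow from~\eqref{eq:grad} and~\eqref{eq:conv}. Next, $P_\tau D_5\lesssim(1+\tau)^{-5/2}$ and $P_\tau(\jp XD_5)\lesssim\jp X(1+\tau)^{-2}$. Thus $\|\jp X^jD_5\hat\psi\|_1\lesssim\|\jp X^jq_k'\|_1$ for $j=0,1$, and
\[
\|u_k\|_1\lesssim s_k^2\|q_k'\|_1,\qquad\|\jp X^j\nabla u_k\|_1\lesssim s_k^{1+j}\|\jp X^jq_k'\|_1 .
\]
This gives (b).

\emph{Step 4: Proof of (c).} From $H_kF_k=(W^<+W_k)F_k$ we obtain
\[
W_k=w_k-W^<\psi/F_k,\qquad w_k:=-\big(q_k''F^<+e^{-s_k^2H_k}(q_k'F^<)\big)/F_k .
\]
Here $\|W^<\psi\|_1\prec\rho^{9/5}$. Also $\|W_4\|_\infty\lesssim s_4^{-9}+r^{-4}\lesssim\rho^3$, as announced.

Say that $w$ has scale $s$ and mass $\mu$ if $|w|\le P_{s^2}\tilde w$ with $\|\tilde w\|_1\le\mu$. Marginals commute with the heat flow, so in this case
\begin{equation}\label{eq:scale}
\|w\|_*\lesssim\mu\big((\rho s^3)^{-1/2}+(\rho s^3)^{-(k-1)/2}\big),\qquad\int|w|D_4\lesssim\mu s^{-4}.
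\end{equation}
The kernel $w_4$ has scale $s_4$ and mass $O(1)$, whence $\|w_4\|_*\lesssim\rho^{1/10}$. The second term of $w_5$ has scale $s_5$ and mass $\prec s_5^2$.

We split $q_5''$ dyadically according to $\min_T|X_T|\sim s\ge s_5$. On such a piece the majorants of Step 1 change by a bounded factor over distances $cs$. So the piece has scale $s$, and its mass is $\prec s^2e^{-cs/r}+1$. There are $O(\log\xi)$ pieces. It follows that $\|w_5\|_1\prec r^2$ and
\[
\|w_5\|_*\prec\rho^{-1/2}r^{1/2}+\rho^{-2}s_5^{-4}\lesssim\rho^{-1+\delta/2}.
\]

\emph{Step 5: Proof of (d).} We use $|1-F_kf_k|\lesssim D_4$, the second bound in~\eqref{eq:scale}, and $e^{-\tau H_k}f_k=f_k$. They give
\begin{equation}\label{eq:intw}
\int w_k=\int w_kF_kf_k+o(\rho^{5-k})=-\int q_kF^<f_k+o(\rho^{5-k}).
\end{equation}
Let $q_4^\infty$ be defined like $q_4$, with $v_3$ in place of $u_3$. By~\eqref{eq:u3},
\[
\int\big|q_4(F^<f_4-1)-q_4^\infty(f_4^<f_4-1)\big|\lesssim r^{-4}+\int D_9\jp X^{-1}(r+|X|)^{-4}\lesssim r^{-2}.
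\]
Moreover $\int q_4=24\int|\nabla\bar u_3|^2$ and $\int q_4^\infty=24\int|\nabla\bar v_3|^2$. With~\eqref{eq:Gamma} this proves (d) for $k=4$.

Since $|F^<-f_4|\lesssim D_4$, the estimate~\eqref{eq:pos} shows that $F_4\to f_4$ uniformly. Also $H_4F_4\to0$ uniformly. By elliptic regularity, $u_4\to v_4$ in $C^1_{\rm loc}$. The part $q^{\rm loop}$ of~\eqref{eq:intw} thus converges to the corresponding part of~\eqref{eq:bk}, by dominated convergence.

Now consider a term $(T,T')$ of $q^{\rm tree}$. We may subtract $e^{-2u_T-2u_{T'}}$ from $F^<f_5$, because $\int e^{-2u_3}\nabla_1u_3\,dx_2dx_3=0$. Where $|X_T|\le|X_{T'}|$, we use~\eqref{eq:fk} and (a) in the form
\[
|F^<f_5-e^{-2u_T-2u_{T'}}|\lesssim r^{-4}+\sum_{T''\ne T}\jp{X_{T''}}^{-4}.
\]
The term $r^{-4}$ contributes $O(r^{-2})$. The rest of the integrand is dominated by the functions $\jp{X_T}^{-5}\jp{X_{T''}}^{-4}\jp X^{-5}$. These are integrable, since their mass on $|X|\sim s$ is $O(s^{-2}\log s)$. Dominated convergence finishes the proof. It also shows that~\eqref{eq:bk} converges absolutely.
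\end{proof}

\begin{proof}[Proof of~\eqref{eq:b4}]
By definition, $b_4=\int f_4H_4f_4^<$. The kernel $w=f_4^<-1+\sum_T\omega(X_T)$ is $O(D_4\jp X^{-4})$, and $|\nabla f_4|\lesssim D_5$. Since $H_4f_4=0$, we get $\int wH_4(\chi_0(|X|/R)f_4)=O(1/R)$. Hence $\int f_4H_4w=0$. It remains to note that
\[
H_4\Big(1-\sum_T\omega(X_T)\Big)=-\sum_{T\ne T'}V_T\,\omega(X_{T'}).\qedhere
\]
\end{proof}

\subsection{The renormalized energy}

\begin{proposition}\label{prop:short}
For admissible states and $\rho^{-1/3}\le\ell\le\xi$,
\[
\cE(\Psi)=\cD+e_0+\Gamma-g\int_p\gamma+\rho g\,\E\big[m^2+\tfrac13m^3\big]+\mathcal R+o(\rho^5),
\]
where $|\mathcal R|\prec\rho^{3+2\delta}\cX_\ell+\rho^{4+\delta/2}\cX_\ell^{1/2}+\rho^3\hbar\|m\|_{(2)}$.
\end{proposition}

\begin{proof}
We first check that $\rho^k\|W_k\|_1\prec\rho^{5+1/10}$ for $k\ge6$. Consider a term $\nabla u_S\cdot\nabla u_{S'}$ with $|S|\le|S'|$, and use Lemma~\ref{lem:u45}(a),(b).
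\begin{itemize}
\item Let $|S\cap S'|=1$ and $k\ge7$. The norm is at most $\|\nabla u_{|S|}\|_1\|\nabla u_{|S'|}\|_1\prec\rho^{-19/10}$.
\item Let $|S\cap S'|=1$ and $k=6$. We fix $S'$ and sum over the common index. By~\eqref{eq:mom}, the sum has norm $\lesssim\|\nabla^2u_3\|_1\|\jp X\nabla u_4\|_1\prec\rho^{-4/5}$.
\item Let $|S\cap S'|\ge2$. The marginal of $|\nabla u_S|$ on $S\cap S'$ is bounded if $|S|\le4$ or $|S\cap S'|=4$, and then the norm is $\prec\rho^{-9/10}$. Otherwise $k\ge7$, the marginal is $\prec\xi$, and the norm is $\prec\rho^{-19/10}$.
\end{itemize}
So these terms are negligible in~\eqref{eq:gsr}, by~\eqref{eq:crude}. The same holds for $W_k-w_k$, $k=4,5$. We apply~\eqref{eq:P1} to $w_3,w_4,w_5$, using~\eqref{eq:w3} and Lemma~\ref{lem:u45}(c),(d).

The remaining term is $\frac b6\rho^3\Av(h_t)$. With $n_j=\sum_{y\in Y}\phi_t(y)^j$ we have $n_1=\rho(1+m)$ and $\|n_j\|_{(2)}\lesssim\rho^j\hbar^{j-1}$. Therefore
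\begin{align*}
\rho^3\Av(h_t)&=\E[n_1^3-3n_1n_2+2n_3]\\
&=\rho^3\E(1+m)^3-3\rho^2\int_p\gamma+O\big(\rho^3\hbar\|m\|_{(2)}+\rho^3\hbar^2\big).
\end{align*}
Since $\E m=0$, the claim follows.
\end{proof}

\subsection{Adding a particle}
Let $I(x)=U(Y\cup\{x\})-U(Y)$ and $\bar I=\frac12\rho^2\int u_3$. The next lemma shows that $I$ is bounded, except on very crowded configurations.

\begin{lemma}\label{lem:I}
There are a constant $C_0$ and a smooth, translation invariant function $U_*(Y)$ whose increment $I_*(x)=U_*(Y\cup\{x\})-U_*(Y)$ is non-negative and satisfies
\begin{equation}\label{eq:Istar}
|I|\le C_0-1+I_* .
\end{equation}
Let $\zeta=\min(1,|I-\bar I|+I_*)$. In admissible states, $\E^\#(I_*^2+|\nabla I_*|^2)\lesssim\rho^{100}$ and
\begin{equation}\label{eq:zeta}
\E^\#\zeta^2\prec\rho^2+\rho^{4\delta}\cX_\ell,\qquad\E(P_t\zeta)^2\prec\rho^{2+\delta}+\rho^{4\delta}\cX_\ell .
\end{equation}
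\end{lemma}

\begin{proof}
Let $s,s'$ run over the dyadic numbers in $[1,C\xi]$, and put $\nu_s=1+\rho^{1-\delta/2}s^3$. For a large integer $M=M(\delta)$ and a large constant $C_1$, define
\[
\mathcal C(x;Y)=\sum_s\nu_s^{-M}\sum_{X\subset Y,\ \#X=M}\chi_0\Big(\frac{|X|}{C_1s}\Big)\chi_0\Big(\frac{|x-\bar x|}{C_1\xi}\Big),
\]
where $\bar x$ is the center of mass of $X$. Let $U_*(Y)=\sum_{y\in Y}\mathcal C(y;Y\setminus\{y\})$. Then $I_*\ge\mathcal C$.

A ball of radius $s$ within distance $C\xi$ of $x$ contains at most $C\nu_s(1+\mathcal C)^{1/M}$ points. By~\eqref{eq:u3} and Lemma~\ref{lem:u45}(a), $|I|(1+\mathcal C)^{-4/M}$ is thus bounded by a constant times
\[
1+\sum_ss^{-4}e^{-cs/r}\nu_s^2+\sum_{s\le s'}s^{-2}s'^{-5}\nu_s^2\nu_{s'}+\sum_ss^{-5}\nu^2_{\min(s,\rho^{-1/3})}\nu_s^2\lesssim1 .
\]
For $M>4$ this gives~\eqref{eq:Istar}.

Let $n_Q$ be the number of points in $Q$. We have
\[
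I_*+|\nabla I_*|\lesssim(1+n_{B(x,C\xi)})\sum_s\sum_Q\nu_s^{-M}\binom{n_Q+1}M,
\]
where $Q$ runs over $O(\xi^3)$ fixed balls of radius $Cs$. The fourth moment of each summand is $\lesssim\nu_s^{-4M}\sum_{j=M-1}^{4M}(\rho s^3)^j\lesssim\rho^{\delta(M-1)/2}$. For large $M$ this proves the moment bound on $I_*$.

By Lemma~\ref{lem:u45}(b), the part of $I$ coming from $u_4$ and $u_5$ has first absolute moment $\prec\rho^{11/5}$. This is enough for~\eqref{eq:zeta} because $\zeta\le1$. The rest of $I$ is $\frac12\rho^2\Sigma_{u_3}$, so~\eqref{eq:P2} and~\eqref{eq:a} give the first bound. For the second one we apply~\eqref{eq:P2} to $u_3^{\rm far}$ only. The near part is non-negative, and $\|\rho^2P_t\Sigma_{u_3^{\rm near}}\|_{(2)}\lesssim\rho^2s_4^2=\rho^{6/5}$ by~\eqref{eq:crude}, \eqref{eq:prod2} and~\eqref{eq:a}.
\end{proof}

\section{Sound waves}\label{sec:long}

\subsection{The Bogoliubov kernel}
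For $0<\varepsilon\le1$ consider the Fourier multipliers
\[
K_0=\tfrac12\Big(\sqrt{1+4g/p^2}-1\Big),\qquad K=(\varepsilon+K_0^{-1})^{-1}.
\]
They satisfy $p^2K_0(1+K_0)=g$ and $K_0-K=\varepsilon KK_0$. We use the same letter for a multiplier and its convolution kernel.

We have $K_0^{-1}=\mathcal A(p^2)$, where $\mathcal A(x)=(x+\sqrt x\sqrt{x+4g})/2g$. This function is positive on $(0,\infty)$, vanishes at $0$, and maps the upper half-plane holomorphically into itself. It is therefore a complete Bernstein function. We use two consequences, for which see~\cite[Chapters 5--7]{SSV}. First, $e^{-\tau\mathcal A(p^2)}$ is convolution with a probability measure. Second, $1/(\varepsilon+\mathcal A)$ is a Stieltjes function, so there is a positive measure $\varsigma$ on $(0,\infty)$ with
\[
K=\int\frac{d\varsigma(s)}{p^2+s},\qquad\int d\varsigma=g,\qquad\int\frac{d\varsigma(s)}s=\frac1\varepsilon .
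\]
Thus $K$ is a positive mixture of Yukawa potentials, and $p^2K$ is a measure of total variation at most $2g$. Let $\kappa=P_tK$. For $\varepsilon\ge\rho^{2\delta}$, the usual bounds on Yukawa potentials and Jensen's inequality give
\begin{equation}\label{eq:K}
\begin{gathered}
\|\nabla K\|_1\lesssim\sqrt{g/\varepsilon},\qquad\|\nabla^2\kappa\|_1\lesssim g\log\big(2+(\varepsilon gt)^{-1}\big)\prec\rho^2,\\
|\nabla\kappa(x)|\lesssim g(r+|x|)^{-2},\qquad\|\nabla^2\kappa\|_2\lesssim gr^{-3/2},\qquad\|\nabla^2\kappa\|_\infty\lesssim gr^{-3}.
\end{gathered}
\end{equation}

We also define
\begin{gather*}
B_0=g-p^2K(1+K),\qquad B_1=p^2K^2(1-\gamma),\qquad B=B_0+B_1,\\
\mathcal I=\gamma^2\big(g^2/p^2-p^2K^2\big)+2g\gamma(1-\gamma)\big(g/p^2-K\big).
\end{gather*}
The identities for $K_0$ and $K$ imply
\begin{equation}\label{eq:B}
0\le B_0\le2\varepsilon g^2/p^2,\qquad0\le B\lesssim g(1+\xi^2p^2)^{-1},\qquad0\le\mathcal I\le8gK_0^2 .
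\end{equation}
We rescale $p$ by $\sqrt g$ and note that $gt\to0$. Dominated convergence and the substitution $|p|=2\sqrt g\sinh s$ show that, as $(\rho,\varepsilon)\to(0,0)$,
\begin{equation}\label{eq:const}
g^{-5/2}\int_p\mathcal I\longrightarrow\frac1{2\pi^2}\int_0^\infty(2e^{-2s}-e^{-4s})(e^s+e^{-s})\,ds=\frac{16}{15\pi^2}.
\end{equation}
Note that $\frac{16}{15\pi^2}g^{5/2}=\frac{2\sqrt2}{15\pi^2}b^{5/2}\rho^5$.

\subsection{Completing the square}
Let $\eta=\rho^{3/4}$ or $\eta=\infty$. Let $\theta$ be the field $m$ truncated at $\pm\eta$, and put
\[
\beta=m-\theta,\qquad A=-\nabla\kappa*\theta,\qquad\cD_A=L^{-3}\sum_i\big\|\nabla_i\Psi+\Psi(\nabla_iU-A(x_i))\big\|^2 .
\]
The truncation will control rare, large density fluctuations in the lower bound. In a regular state,~\eqref{eq:P2} gives
\begin{equation}\label{eq:m2}
\E m^2+\E m_{t/2}^2\prec\hbar .
\end{equation}

\begin{proposition}\label{prop:master}
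For regular states and $\rho^{2\delta}\le\varepsilon\le1$,
\[
\cE(\Psi)=\cD_A+e_0+\int_p(\mathcal I-B\gamma)+\rho\,\E\Big[g\big(m^2+\tfrac13m^3\big)-m\,p^2K\theta-\theta\,p^2K^2\gamma\,\theta\Big]+\mathcal R',
\]
where
\[
|\mathcal R'|\le\tfrac13\rho g\,\E\beta^2+C\varepsilon^{-1}\rho^3\|m_{t/2}\|_{(3)}\|\theta\|_{(3)}^2+o(\rho^5).
\]
\end{proposition}

\begin{proof}
By regularity and~\eqref{eq:m2}, $\mathcal R=o(\rho^5)$ in Proposition~\ref{prop:short}. Integration by parts gives
\begin{equation}\label{eq:square}
\cD=\cD_A+L^{-3}\,\E\sum_i\Big(-\operatorname{div}_{x_i}[A(x_i)]-|A(x_i)|^2+2A(x_i)\cdot\nabla_iU\Big).
\end{equation}

\emph{Step 1: The divergence.} Differentiating the argument of $A$ contributes $-\rho\,\E[m\,p^2K\theta]$. The dependence of $\theta$ on $x_i$ contributes
\[
\rho^{-1}\E\Big[\1(|m|\le\eta)\sum_{y\in Y}\nabla\kappa(y)\cdot\nabla\phi_t(y)\Big]=\int_pp^2K\gamma+O\big(gr^{-3}\|m\|_{(2)}/\eta\big).
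\]
Here we used~\eqref{eq:K} and the inequalities of Cauchy--Schwarz and Chebyshev. The error is $\prec\rho^{5+1/4-9\delta/2}$.

\emph{Step 2: The square.} Let $A'=\nabla K*\theta$. We insert
\[
\phi_t(x-y)\phi_t(x-y')=\phi_{2t}(y-y')\,\phi_{t/2}\big(x-\tfrac{y+y'}2\big)
\]
and obtain
\[
L^{-3}\E\sum_i|A(x_i)|^2=\rho\int\phi_{2t}(y)\,\E\big[(1+m_{t/2}(y/2))\,A'(y)\cdot A'(0)\big]dy .
\]
By H\"older's inequality and~\eqref{eq:K}, this equals $\rho\,\E[\theta\,p^2K^2\gamma\,\theta]$ up to the second term in the bound on $\mathcal R'$.

\emph{Step 3: The cross term.} It equals $2\sum_{k=3}^5\E[\theta Z_k]$, where
\[
Z_k=\frac{\rho^k}{k!}\Sigma_{z_k},\qquad z_k(y,X)=-\sum_{i=1}^k\nabla\kappa(x_i-y)\cdot\nabla_iu_k(X).
\]
Note that $\int z_k\,dy=0$. By~\eqref{eq:mom}, $|z_k|$ is bounded by $C|X||\nabla u_k|$ times an average of $|\nabla^2\kappa(y-x_*)|$ over convex combinations $x_*$ of the $x_i$.

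For $k=4,5$, admissibility, $|\theta|\le|m|$ and Lemma~\ref{lem:u45}(b) give $\E|\theta Z_k|\lesssim\rho^k\|z_k\|_1\prec\rho^{5+1/10}$. For $k=3$, the bounds~\eqref{eq:prod2}, \eqref{eq:a} and~\eqref{eq:K} give
\begin{equation}\label{eq:z}
\|z_3^{\rm near}\|_1+\|z_3^{\rm near}\|_\circ\prec\rho^2s_4^2,\qquad\|z_3^{\rm far}\|_1\prec\rho^{2\delta},\qquad\|z_3^{\rm far}\|_*\prec\rho^{1+\delta/2}.
\end{equation}
By~\eqref{eq:crude} and~\eqref{eq:m2}, $\E|\theta Z_3^{\rm near}|\prec\hbar^{1/2}\rho^5s_4^2=\rho^{5+1/5-3\delta/2}$. By~\eqref{eq:P2}, $\|Z_3^{\rm far}\|_{(2)}\prec\rho^{4+\delta/2}$, so
\[
2\,\E|\beta Z_3^{\rm far}|\le\tfrac13\rho g\,\E\beta^2+o(\rho^5).
\]

It remains to compute $\E[mZ_3^{\rm far}]$. Let $z'$ be the convolution of $z_3^{\rm far}$ with $\phi_t$ in $y$, and let $z''(X)=\sum_{j=1}^3z'(x_j,X)$. Since $\E Z_3^{\rm far}=0$,
\[
\E[mZ_3^{\rm far}]=\tfrac16\rho^3\Av(z')+\tfrac16\rho^2\Av(z'').
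\]
The first term is $\prec\rho^{5+\delta/2}$ in absolute value, by~\eqref{eq:P1} and~\eqref{eq:z}. In the second we have $|z''|\lesssim gr^{-3}\mathsf a^{\rm far}$. By~\eqref{eq:P1} and~\eqref{eq:a} we may replace $\Av(z'')$ by $\int z''$ and then drop the restriction $|X|>s_4$, at a cost $o(\rho^5)$. Using~\eqref{eq:bar} and~\eqref{eq:K}, we find
\[
\E[mZ_3^{\rm far}]=-\rho^2\int\nabla P_t\kappa\cdot\nabla\bar u_3+o(\rho^5)=-g\int_pK\gamma(1-\gamma)+o(\rho^5).
\]

The constants from Proposition~\ref{prop:short} and from Steps 1 and 3 add up to
\[
\Gamma+\int_p\big((p^2K-g)\gamma-2gK\gamma(1-\gamma)\big)=\int_p(\mathcal I-B\gamma).\qedhere
\]
\end{proof}

\section{Lower bound}\label{sec:LB}

The ground state of $H_N$ on the torus is unique and positive, and hence translation invariant.

\subsection{A priori estimates}

\begin{lemma}\label{lem:ruelle}
Let $\rho=N/L^3$ and assume that $E_N-E_{N-k}\le Ck\rho^2$ for $1\le k\le N$. Then the ground states $\Psi$ of $H_N$ are admissible.
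\end{lemma}

\begin{proof}
\emph{Step 1: A rough energy bound.} Consider three particles in a Neumann cube of large side $s$. Write their wave function as $\psi=\psi_0+\psi_1$, where $\psi_0$ is its mean. The Poincar\'e inequality and the Sobolev inequality in one particle variable give $\int V|\psi_1|^2+s^{-2}\|\psi_1\|^2\lesssim\|\nabla\psi\|^2$. Also $\int V|\psi_0|^2\gtrsim s^{-6}\|\psi_0\|^2$. So the ground state energy is at least $cs^{-6}$. Dividing $n$ particles into triples, we get for their Neumann energy
\begin{equation}\label{eq:Neu}
E^{\rm Neu}(n,s)\ge cs^{-6}(n-2).
\end{equation}
Let $\Lambda$ be a large constant. We divide a cube of side $\xi$ into cubes with $s^{-6}\sim\Lambda\rho^2$ and obtain $E^{\rm Neu}(n,\xi)\ge\Lambda\rho^2(n-C_\Lambda\rho\xi^3)$.

\emph{Step 2: Moments at scale $\xi$.} Let $Q$ be the cube of side $\xi$ centered at $0$. For $j\in\mathbb N$ put
\[
\cN=1+\sum_ie^{-2|x_i|/\xi},\qquad\Theta_i=e^{-|x_i|/\xi}\cN^j .
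\]
Then $|\nabla\Theta_i|\le C_j\rho\,\Theta_i$, and $\langle\Theta_i\Psi,(H_N-E_N)\Theta_i\Psi\rangle=\E|\nabla\Theta_i|^2$. The part of $H_N$ which does not involve $x_i$ is at least $E_{N-1}$. Hence
\[
\Big\langle\Theta_i\Psi,\Big(-\Delta_i+\sum_{T\ni i}V_T\Big)\Theta_i\Psi\Big\rangle\le C_j\rho^2\,\E\Theta_i^2 .
\]
We move $e^{-|x_i|/\xi}$ out of the derivative, keep only the region $x_i\in Q$, and sum over $i$. Step 1, applied to the function $\cN^j\Psi$ and the particles in $Q$, gives
\[
\Lambda\,\E\big[\cN^{2j}(n_Q-C_\Lambda\rho\xi^3)\big]\le C_j\,\E\cN^{2j+1}.
\]
Now $\cN\gtrsim n_Q$, while $\|\cN\|_{(2j+1)}\lesssim\|n_Q\|_{(2j+1)}$ by translation invariance. Taking $\Lambda$ large, depending on $j$, we conclude that $\|n_Q\|_{(2j+1)}\lesssim\rho\xi^3$.

\emph{Step 3: Pointwise bounds.} We argue as in~\cite{HO}. The vector $\psi(X)=a_{x_1}\cdots a_{x_k}\Psi$ satisfies $\langle\psi,-\Delta_X\psi\rangle\le(E_N-E_{N-k})\|\psi\|^2$, because $V\ge0$. So $\varphi=\|\psi\|=\sqrt{\rho^{(k)}}$ obeys $-\Delta\varphi\le Ck\rho^2\varphi$ in the sense of distributions. By Step 2,
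\[
\varphi\le e^{Ck}P_{\xi^2}\varphi\le e^{Ck}\big(P_{\xi^2}\rho^{(k)}\big)^{1/2}\lesssim\rho^{k/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:reg}
Admissible states with $\cE(\Psi)\le e_0+C\rho^5$ are regular.
\end{lemma}

\begin{proof}
We use Proposition~\ref{prop:short} with $\ell=r$. Since $m\ge-1$, $\Gamma\ge0$ and $g\int_p\gamma\lesssim\rho^3\hbar$, it gives
\begin{equation}\label{eq:apriori}
\rho^{-3}\cD+\E m^2\prec\hbar+\rho^{2\delta}\cX_r .
\end{equation}
Let $\tilde I$ be $I$ truncated at $\pm C_0$, and let $\varphi_x=e^{\tilde I(x)}a_x\Psi$. We have $\cD=\|(\nabla_x+\nabla I(x))a_x\Psi\|^2$. Therefore
\[
\|\nabla_x\varphi_x\|^2\lesssim\cD+\rho\,\E_0\big[|\nabla I|^2\1(I_*\ge1)\big]\lesssim\cD+\rho^{10},
\]
by Lemma~\ref{lem:I} and the bound $|\nabla I|\lesssim n_{B(0,C\xi)}^4$. Moreover,
\[
|a_x\Psi-a_0\Psi|\lesssim|\varphi_x-\varphi_0|+(\zeta(x)+\zeta(0))\,a_0\Psi .
\]
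By~\eqref{eq:zeta}, the last term in the definition of $\cX_r$ is thus $\prec r^2\cD/\rho+\rho^2+\rho^{4\delta}\cX_r$. Together with~\eqref{eq:apriori}, this gives $\cX_r\prec\hbar+\rho^{2\delta}\cX_r$, and so $\cX_r\prec\rho^{2-3\delta}$. The hypothesis does not involve $\delta$, which may therefore be taken arbitrarily small.
\end{proof}

\subsection{Proof of the lower bound in Theorem~\ref{thm}}
Let $e_1(\rho)$ be the polynomial on the right side of~\eqref{eq:main}. Given $N=\rho L^3$, put $\mu=\rho^2\int V$, and let $N'$ minimize $E_n-\mu n$ over $0\le n\le N$. The constant trial function gives $E_N\le\mu N/6$, so $N'\ge5N/6$. By minimality,
\[
E_{N'}-E_{N'-k}\le k\mu,\qquad E_N\ge E_{N'}+\mu(N-N').
\]
Since $b\le\int V$, we have $e_1'\le\mu$ on $[0,\rho]$. It is therefore enough to prove the bound for the ground state with $N'$ particles, whose density we call $\rho$ again. This state is admissible by Lemma~\ref{lem:ruelle}. We may assume $\cE(\Psi)\le e_1(\rho)$, and then it is regular by Lemma~\ref{lem:reg}.

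We apply Proposition~\ref{prop:master} with $\delta=1/100$, $\varepsilon=\rho^{2\delta}$ and $\eta=\rho^{3/4}$, and we drop $\cD_A\ge0$. By~\eqref{eq:m2} and interpolation, $\|m_{t/2}\|_{(3)}\prec\hbar^{1/3}$. So the second term in the bound on $\mathcal R'$ is $\prec\rho^{5+1/6-3\delta}$.

Since $m\ge-1$, we have $m^3\ge-\beta^2-3\eta m^2$. Also $\theta\beta=\eta|\beta|$ and $|p^2K\theta|\le2g\eta$, so that
\[
2g\,\theta\beta-\beta\,p^2K\theta\ge0
\]
pointwise. As $\rho g\eta\,\E m^2=o(\rho^5)$, we obtain
\begin{equation}\label{eq:LB}
\cE(\Psi)\ge e_0+\int_p(\mathcal I-B\gamma)+\rho\,\E[\theta B\theta]+\tfrac13\rho g\,\E\beta^2-o(\rho^5).
\end{equation}

The kernel of $B_1=(p^2K)^2\int_0^{2t}e^{-\tau p^2}d\tau$ has integral zero and total variation $O(g\rho^{2\delta})$. Using $B\ge B_1\ge0$ and $\rho^{3+4\delta}\hbar=\rho^{5+\delta}$, we get
\[
\rho\,\E[\theta B\theta]\ge\rho\,\E[mB_1m]-2\rho\,\E[\beta B_1m]\ge\rho\,\E[mB_1m]-\tfrac13\rho g\,\E\beta^2-o(\rho^5).
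\]
Finally, $\rho\,\E[mB_1m]=\int_pB_1\gamma+\rho\Av(w)$ for the two-body kernel $w=P_{2t}B_1$. By~\eqref{eq:P1},
\[
\rho|\Av(w)|\prec\rho^{3+2\delta}(\rho^2+\rho\hbar^{1/2})\lesssim\rho^{5+\delta/2}.
\]
Thus~\eqref{eq:LB} becomes $\cE(\Psi)\ge e_0+\int_p\mathcal I-\int_pB_0\gamma-o(\rho^5)$. By~\eqref{eq:B}, $\int_pB_0\gamma\lesssim\varepsilon g^2/r\lesssim\rho^{5+\delta}$. The lower bound now follows from~\eqref{eq:const}.\qed

\section{Upper bound}\label{sec:UB}

States with a variable particle number may be used as trial states. Indeed, an $N$-particle function on the torus can be localized to a Dirichlet cube of side $L+\sqrt L$ at a cost $O(N/L)$. Filling space with well separated copies gives $E_N\ge L'^3e_{\rm 3B}(N/L'^3)-CN/L$, where $L'=L+2\sqrt L$. By convexity, $e_{\rm 3B}(\rho)\le\liminf_{L\to\infty}\cE(\Psi)$ for states of mean density $\rho$.

In this section $\delta=1/100$, and $\varepsilon\in(0,1]$ is fixed. Constants may depend on $\varepsilon$.

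\subsection{The trial state}
For $z>0$ let $\Psi$ be the normalized vector whose $N$-particle components are proportional to
\[
\frac{z^{N/2}}{\sqrt{N!}}\exp\Big(-U-U_*-\frac1\rho\sum_{i<j}(P_{2t}K)(x_i-x_j)\Big).
\]
Put $\Phi_0=Km$ and $\Phi=P_t\Phi_0$. Both fields are at least $-1/\varepsilon$. We have $a_x\Psi=\sqrt{\lambda(x)}\,\Psi$, where
\[
\lambda=z\exp\big(-2/\varepsilon-2\Phi-2I-2I_*\big)\le Cz
\]
by~\eqref{eq:Istar}. Hence $\Psi$ is well defined, and its correlation functions are bounded by $(Cz)^k$.

The density $\E\lambda$ is continuous in $z$ and tends to $0$ with $z$. It exceeds $\rho$ at $z=2e^{2/\varepsilon}\rho$. Otherwise we would have $\E\Phi\le0$, and since $\E|I+I_*|=o(1)$, Jensen's inequality would give $\E\lambda\ge(2-o(1))\rho$. We can thus choose $z\lesssim\rho$ so that the density is exactly $\rho$. The resulting states are admissible, and $\lambda\lesssim\rho$.

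For a function $\Theta(Y)$, the relation $a_x\Psi=\sqrt{\lambda(x)}\,\Psi$ gives the Georgii--Nguyen--Zessin identity (see~\cite{NZ}) in the form
\begin{equation}\label{eq:GNZ}
\E[\Theta\,m_\tau]=\E\big[\Theta\,P_\tau(\lambda/\rho-1)\big]+\E\int\phi_\tau(x)\frac{\lambda(x)}\rho\big(\Theta(Y\cup\{x\})-\Theta(Y)\big)dx .
\end{equation}

\begin{lemma}\label{lem:trial}
The trial states are regular and satisfy $\E|m|^3+\E|m_{t/2}|^3=o(\rho^2)$. For every real, even multiplier $\mathsf B$ with $|\mathsf B|\lesssim(1+\xi^2p^2)^{-1}$,
\begin{equation}\label{eq:S}
\E[m\,\mathsf Bm]=\frac1\rho\int_p\frac{\mathsf B\gamma}{1+2K\gamma}+o(\rho^2).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal Y=\hbar^{3/2}+\E(P_t\zeta)^2$. With the constant $c_*=z\rho^{-1}e^{-2/\varepsilon-2\bar I}\le2$, we have
\begin{equation}\label{eq:lambda}
\lambda/\rho=c_*e^{-2\Phi}+O(\zeta).
\end{equation}

\emph{Step 1: Third moments.} The function $\mathsf F(s)=c_*e^{-2s}-1$ is decreasing and Lipschitz on $[-1/\varepsilon,\infty)$. For $\tau\in\{t,t/2\}$, \eqref{eq:lambda} and the bound $r\|\nabla K\|_1\lesssim\rho^\delta$ give
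\[
\big\|P_\tau(\lambda/\rho-1)-\mathsf F(\Phi_0)\big\|_{(3)}\lesssim\mathcal S:=\mathcal Y^{1/3}+\rho^\delta\|m\|_{(3)} .
\]
Since $\E\lambda=\rho$, it follows that $|\E\mathsf F(\Phi_0)|\lesssim\mathcal S$ and $\|\mathsf F(\Phi_0)\|_{(3)}\lesssim\mathcal S+\|\Phi_0\|_{(3)}$.

We use~\eqref{eq:GNZ} with $\Theta=|\varphi|\varphi$, where $\varphi$ is one of $\Phi_0$, $m$, $m_{t/2}$. Adding a particle changes $\varphi$ by $O(\hbar)$, and $\hbar\le\mathcal S^2$. Therefore
\begin{equation}\label{eq:L3}
\E[|\varphi|\varphi\,m_\tau]\le\E[|\varphi|\varphi\,\mathsf F(\Phi_0)]+C\mathcal S\big(\|\varphi\|_{(3)}^2+\mathcal S^2\big).
\end{equation}
Take first $\varphi=\Phi_0$ and $\tau=t$. We have $m=(\varepsilon+\mathcal A(p^2))\Phi_0$, and the semigroup $e^{-s\mathcal A(p^2)}$ contracts $L^3$. So the left side is at least $\varepsilon\|\Phi_0\|_{(3)}^3$. An increasing and a decreasing function of $\Phi_0$ have non-positive covariance, so the first term on the right is at most $C\mathcal S\|\Phi_0\|_{(3)}^2$. Thus $\|\Phi_0\|_{(3)}\lesssim\mathcal S$.

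Taking next $\varphi=m_\tau$ in~\eqref{eq:L3} gives $\|m_\tau\|_{(3)}\lesssim\mathcal S$. We absorb the term $\rho^\delta\|m\|_{(3)}$ and find
\begin{equation}\label{eq:third}
\E\big(|\Phi|^3+|m|^3+|m_{t/2}|^3\big)\lesssim\mathcal Y .
\end{equation}

\emph{Step 2: Linearization.} We have $e^{-2\Phi}=1-2\Phi+O(|\Phi|^{3/2})$ and $\E\Phi=0$. The expectation of~\eqref{eq:lambda} thus gives $|c_*-1|\lesssim\mathcal Y^{1/2}$. Hence $\mathcal Q=\lambda/\rho-1+2\Phi$ satisfies
\[
|\mathcal Q|\lesssim\mathcal Y^{1/2}+|\Phi|^{3/2}+\zeta,\qquad\E(P_t\mathcal Q)^2\lesssim\mathcal Y .
\]
We use~\eqref{eq:GNZ} with $\tau=t$ and $\Theta=\mathsf B(1+2K\gamma)^{-1}m$. The increment of $\Theta$ is deterministic, and $P_t\Phi=K\gamma m$. Therefore
\begin{equation}\label{eq:lin}
\E[m\,\mathsf Bm]=\frac1\rho\int_p\frac{\mathsf B\gamma}{1+2K\gamma}+O\big(\|\mathsf Bm\|_{(2)}\mathcal Y^{1/2}\big).
\end{equation}
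With $\mathsf B^2$ in place of $\mathsf B$, this gives $\|\mathsf Bm\|_{(2)}^2\lesssim\rho^2+\mathcal Y$. In particular $\E\Phi^2+\E m_{\xi^2}^2\lesssim\rho^2+\mathcal Y$.

\emph{Step 3: Conclusion.} We have
\[
\rho^{-1}\|a_x\Psi-\sqrt\rho\,\Psi\|^2\le\E(\lambda/\rho-1)^2\lesssim\rho^2+\mathcal Y+\E\zeta^2 .
\]
By~\eqref{eq:zeta} with $\ell=\xi$, it follows that $\cX_\xi\prec\rho^2+\rho^{4\delta}\cX_\xi$. Hence $\cX_\xi\prec\rho^2$ and $\mathcal Y\prec\rho^{2+\delta}$. The remaining claims follow from~\eqref{eq:third} and~\eqref{eq:lin}.
\end{proof}

\subsection{Proof of the upper bound in Theorem~\ref{thm}}
We apply Proposition~\ref{prop:master} to the trial state with $\eta=\infty$, so that $\theta=m$ and $\beta=0$. Since $\nabla P_{2t}K(0)=0$, we have
\[
\nabla_i\log\Psi=-\nabla_iU-\nabla_iU_*+A(x_i).
\]
Thus $\cD_A=\rho\,\E_0|\nabla I_*|^2=o(\rho^5)$ by Lemma~\ref{lem:I}. By Lemma~\ref{lem:trial}, $\mathcal R'$ and $\rho g\,\E m^3$ are $o(\rho^5)$. The quadratic terms add up to $\rho\,\E[mBm]$. By~\eqref{eq:B} and~\eqref{eq:S} with $\mathsf B=B/g$, this is at most $\int_pB\gamma+o(\rho^5)$. Therefore
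\[
e_{\rm 3B}(\rho)\le e_0+\int_p\mathcal I+o(\rho^5)
\]
for each fixed $\varepsilon$. We let $\rho\to0$ and then $\varepsilon\to0$, and use~\eqref{eq:const}. This completes the proof of Theorem~\ref{thm}.\qed

\end{document}
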